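\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem*{egs}{Examples}

\def\C{\mathbb{C}}
\def\P{\mathbb{P}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\kk{\mathbf{k}}
\def\cX{\mathcal{X}}
\def\cT{\mathcal{T}}
\def\cD{\mathcal{D}}
\def\cO{\mathcal{O}}
\def\g{\mathfrak{g}}
\def\h{\mathfrak{h}}
\def\Bir{\mathsf{Bir}}
\def\Aut{\mathsf{Aut}}
\def\Der{\mathsf{Der}}
\def\dl{\mathsf{dl}}
\def\vdl{\mathsf{vdl}}
\numberwithin{equation}{section}

\begin{document}

\title{On nilpotent groups of birational transformations in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $X$ be a variety of dimension $n$ in characteristic zero. We prove that every locally nilpotent subgroup of $\Bir(X)$, finitely generated or not, is virtually of derived length at most $n$. We also prove that finitely generated periodic subgroups of $\Bir(X)$ are finite, and that the torsion-free nilpotent quotients of a solvable subgroup have derived length at most $2n$. The bounds $n$ and $2n$ are optimal.
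\end{abstract}

\maketitle

\section{Introduction}

D\'eserti proved in \cite{De} that \emph{a nilpotent subgroup of $\Bir(\P^2(\C))$ is periodic or virtually metabelian}, whatever its number of generators. The analogues of this theorem in higher dimension concern finitely generated groups. Abboud \cite{Ab} showed that \emph{a finitely generated nilpotent group of automorphisms of an $n$-dimensional variety is virtually of derived length at most $n$}. Golota \cite{Go} recently extended this to finitely generated nilpotent groups of birational transformations, and deduced the bound $n+1$ for polycyclic groups. We remove here both the finite generation hypothesis and the exception for periodic groups.

Throughout, $X$ is an irreducible variety of dimension $n\geq1$ over an algebraically closed field $\kk$ of characteristic zero. We write $\dl(G)$ for the derived length of a group $G$, and $\vdl(G)$ for the least derived length of a subgroup of finite index. A group is \textsf{locally nilpotent} if its finitely generated subgroups are nilpotent, and \textsf{periodic} if all its elements have finite order.

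\begin{thm}\label{main}
Let $N$ be a locally nilpotent subgroup of $\Bir(X)$ and $T$ its torsion subgroup. Then:
\begin{itemize}
\item $\vdl(N)\leq n$;
\item if $\dl(N/T)=n$, then $\dl(N)=n$.
\end{itemize}
\end{thm}

\begin{cor}
Let $U$ be the group of upper unitriangular rational matrices of size $2^n+1$, and $Z$ an infinite cyclic subgroup of its center. Then $U/Z$ does not embed in $\Bir(X)$.
\end{cor}

Indeed, $U/Z$ is divisible, so it has no proper subgroup of finite index, and its $n$-th derived subgroup is $\Q/\Z$. All its finitely generated subgroups satisfy $\vdl\leq n$. So Theorem \ref{main} is not a formal consequence of the finitely generated case.

Our methods also apply to two classes of groups that need not be nilpotent. The first statement answers the Burnside problem for $\Bir(X)$. It was known for surfaces \cite{Ca2} and for groups of automorphisms \cite{BL}; for periodic subgroups of $\Bir(\P^2(\C))$, see also \cite{Ur}.

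\begin{thm}\label{burnside}
Every finitely generated periodic subgroup of $\Bir(X)$ is finite. Every periodic subgroup is virtually nilpotent of class at most $2$, and virtually abelian if $X$ is rationally connected.
\end{thm}

\begin{thm}\label{solvable}
Let $G$ be a solvable subgroup of $\Bir(X)$. Every torsion-free nilpotent quotient of $G$ has derived length at most $2n$. In particular, $\dl(G)\leq 2n$ if $G$ is residually torsion-free nilpotent.
\end{thm}

Free solvable groups are residually torsion-free nilpotent \cite{Gru}. Hence \emph{a free solvable group of derived length greater than $2n$ does not embed in $\Bir(X)$}. The bounds in Theorems \ref{main} and \ref{solvable} are attained for $X=\P^n(\C)$.

We do not prove that $\vdl(G)\leq2n$ for every solvable subgroup $G$, and this question is left open. The bound $\dl(G)\leq2n$ is known for connected solvable groups \cite{RUS}, and $\dl(G)\leq5$ for all solvable subgroups of $\Bir(\P^2(\C))$ \cite{FH}.

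We use the $p$-adic method of \cite{BL,CX,Ab}. Hrushovski's theorem is a standard source of periodic points for a single map \cite{Am}; we adapt this to groups. The walls of Section \ref{sec:walls} play the part of the translation axes in \cite{LU}. Bounding a derived length by restriction to invariant subvarieties is an idea found in \cite{Go}. The point count behind Theorem \ref{burnside} is that of \cite{Co1}, and our use of the maximal rationally connected fibration follows \cite{PS1,Gu}.

\section{Some reminders}

\subsection{On nilpotent groups}

We write $G^{(i)}$ for the derived series, $G'=G^{(1)}$, and $\gamma_i(G)$ for the lower central series, with $\gamma_1(G)=G$. Commutators are $[g,h]=ghg^{-1}h^{-1}$.

The elements of finite order of a locally nilpotent group $N$ form a characteristic subgroup $T(N)$, which is the direct sum of its primary components. We set
$$d(N)=\dl(N/T(N)).$$

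Let $N$ be finitely generated and nilpotent. Then its subgroups are finitely generated, $T(N)$ is finite, $N$ is virtually torsion-free, and $d(N)$ is the derived length of the Mal'cev Lie algebra. We use the following standard facts (see \cite{Se}).
\begin{itemize}
\item[(N1)] The number $d(N)$ is unchanged on passing to a subgroup of finite index, and equals $\vdl(N)$. If $K$ is normal in $N$, then $d(N)\leq d(K)+d(N/K)$.
\item[(N2)] A subgroup whose image in $N/N'$ has finite index has finite index in $N$.
\item[(N3)] If $z$ centralizes a subgroup of finite index, then some power $z^e$, $e\geq1$, is central in $N$.
\end{itemize}
For (N3), note that $z$ is central modulo $T(N)$, and choose $z^e$ in a torsion-free normal subgroup of finite index.

\subsection{Globalization and reduction modulo $p$}\label{glob}

Let a group $G$ act birationally on an integral separated scheme $\cX$. For $g\in G$, let $U_g$ be the largest open subset on which $g$ is an open immersion. Gluing copies of $\cX$ along the $U_g$ gives a scheme $\hat\cX$ on which $G$ acts by automorphisms \cite[\S2]{Co2}. It contains $\cX$ as an open subset whose translates cover it, and $U_g=\cX\cap g^{-1}\cX$. In general $\hat\cX$ is neither noetherian nor separated. For a variety $X$, however, every nonempty invariant noetherian open subset of $\hat X$ contains a nonempty invariant open subset that is a variety \cite[Lemmas 3.1 and 5.1]{Co2}.

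Let now $G\subset\Bir(X)$ be generated by a finite symmetric set $\Sigma$. We shrink $X$ so that it is smooth. There are a finitely generated ring $R\subset\kk$ and a smooth separated model of $X$ of finite type over $R$, with geometrically irreducible fibres, such that $U_s$ meets every fibre for each $s\in\Sigma$. By \cite{Cas}, $R$ embeds in $\Z_p$ for some prime $p\geq3$. Base change gives a smooth $\Z_p$-scheme $\cX$ with a faithful birational action of $G$, and every $U_g$ meets the special fibre.

If $G\subset\Aut(X)$, we may arrange that $G$ acts on $\cX$ by automorphisms. By adjoining the coordinates of a point to $R$, we may also arrange that $\cX(\F_p)\neq\emptyset$.

With their Zariski topology, the spaces $\Omega_0=\cX(\overline\F_p)\subset\Omega=\hat\cX(\overline\F_p)$ are irreducible. The Frobenius map $F$ is a homeomorphism of $\Omega$ that commutes with $G$.

\subsection{Polydisks and vector fields}\label{disk}

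Let $q$ be a power of $p$, let $x\in\cX(\F_q)$, and let $G_x$ be its stabilizer. Let $\cO$ be the ring of Witt vectors of $\F_q$. The group $G_x$ acts faithfully on the completed local ring $\cO[[y_1,\dots,y_n]]$ of $\cX_\cO$ at $x$. After the substitution $y=pw$, it acts on the Tate algebra $\cT=\cO\langle w_1,\dots,w_n\rangle$, and this action is affine modulo $p$. Let $G_x^+$ be the kernel of the resulting map to the affine group of $\F_q^n$. Then
\begin{equation}\label{index}
[G_x:G_x^+]\leq q^{n^2+n}.
\end{equation}
The group $G_x^+$ embeds in the group $\cD$ of $\cO$-automorphisms of $\cT$ that are congruent to the identity modulo $p$.

Since $p\geq3$, the series $\log$ and $\exp$ are inverse bijections between $\cD$ and $p\,\Der_\cO(\cT)$, and the Campbell--Hausdorff formula converges (see \cite{Po,CX,Ab}). Thus $\cD$ is torsion-free. The two series also show that $g\in\cD$ fixes a point of $\cO^n$ if and only if the vector field $\log g$ vanishes there.

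For a subgroup $H\subset\cD$, let $\h(H)$ be the closed $\Q_p$-span of $\log H$.

\begin{lem}\label{lie}
The space $\h(H)$ is a Lie algebra. If $K$ is normal in $H$, then $\h([H,K])$ is the closure of $[\h(H),\h(K)]$. Consequently $H$ and $\h(H)$ have the same derived length and the same nilpotency class.
\end{lem}

\begin{proof}
Let $\mathfrak c$ be this closure. The formula
$$[\log h,\log k]=\lim_j p^{-2j}\log[h^{p^j},k^{p^j}]$$
gives $\mathfrak c\subset\h([H,K])$. In particular $\h(H)$ is a Lie algebra, and $\h(K)$ and $\mathfrak c$ are ideals. By the Campbell--Hausdorff formula, the elements of $\cD$ with logarithm in $\mathfrak c$ form a group that contains every $[h,k]$. This is the other inclusion.
\end{proof}

If $H$ is finitely generated and nilpotent, the logarithms of its generators generate a finite-dimensional Lie algebra, which is therefore $\h(H)$. No closure is needed in that case.

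The \textsf{rank} of a Lie algebra $\g$ of derivations of a field $M$ is $\dim_M M\g$. For $\h(H)$, acting on the fraction field of $\cT$, it is at most $n$. In characteristic zero, a Lie algebra of derivations of rank $r$ has derived length at most $2r$ if it is solvable, and at most $r$ if it is nilpotent \cite{MP}. We obtain:

\begin{cor}\label{local}
The group $G_x^+$ is torsion-free. Its derived length is at most $2n$ if it is solvable, and at most $n$ if it is nilpotent.
\end{cor}

We need the following form of the classical argument for the nilpotent bound.

\begin{lem}\label{flag}
Let $\g$ be a nilpotent Lie algebra of derivations of $M$, of finite rank $r\geq1$. Then $[\g,\g]$ has rank at most $r-1$. If the center of $\g$ has rank $s$, then $\dl(\g)\leq r-s+1$.
\end{lem}

\begin{proof}
Let $V\neq M\g$ be the $M$-span of an ideal, and put $J=\g\cap V$. Then $J$ is an ideal and $[\g,V]\subset V$. Choose $c\in\g\setminus J$ central modulo $J$. Put $V_1=V\oplus Mc$, which is again the span of an ideal, and $J_1=\g\cap V_1$.

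Let $\xi=fc+v\in J_1$, with $v\in V$. For $\eta\in J\cup\{c\}$, the bracket $[\eta,\xi]$ lies in $J$ and is congruent to $\eta(f)c$ modulo $V$. Hence $\eta(f)=0$, and every element of $V_1$ annihilates $f$. It follows that $[J_1,J_1]\subset J$.

Starting from $V=0$, the last of these steps gives the first assertion. For the second, start from the span $V$ of the center, with a basis $c_1,\dots,c_s$ of central elements. If $\sum f_ic_i\in\g$, then $c_j(f_i)=0$ for all $i,j$. So $\g\cap V$ is abelian, and $r-s$ steps remain.
\end{proof}

\subsection{Frobenius, fibrations and finite groups}

\begin{thm}[\cite{Hr,Va}]\label{hru}
Let $g$ be a birational self-map of a geometrically irreducible variety $V$ over $\F_p$. For every nonempty open subset $O\subset V(\overline\F_p)$ and every sufficiently large $m$, there is $x\in O\cap U_g$ with $gx=F^mx$.
\end{thm}

\begin{thm}[\cite{Ca1,BMT}]\label{hyp}
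Let $f\in\Bir(X)$. If infinitely many reduced hypersurfaces, possibly reducible, are their own strict transforms under $f$, then $f$ has a nonconstant invariant rational function.
\end{thm}

\begin{thm}[\cite{DF}, Theorem 0.2]\label{df}
Let $f$ be a birational self-map of a complex projective surface, with first dynamical degree $1$. Then either $f$ preserves a unique fibration, or a power of $f$ is birationally conjugate to an element of $\Aut^0(S)$ for some smooth projective surface $S$.
\end{thm}

\begin{thm}[\cite{PS1,PS2,Bi}; see \cite{Gu}, \S3]\label{jordan}
Suppose that $X$ is rationally connected or not uniruled. There are integers $J$ and $r$ such that every finite subgroup of $\Bir(X)$ is generated by $r$ elements and has an abelian subgroup of index at most $J$.
\end{thm}

For arbitrary $X$, the finite subgroups of $\Bir(X)$ have subgroups of bounded index that are nilpotent of class at most $2$ \cite{Gu}.

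These properties pass to locally finite groups. If every finite subgroup of such a group has an abelian subgroup (resp.\ a subgroup of class at most $2$) of index at most $J$, then so does the group itself. Indeed, an inverse limit of nonempty finite sets is nonempty.

\section{Walls and periodic points}\label{sec:walls}

Let $Y$ be an irreducible topological space of finite Krull dimension, and $U$ a nonempty noetherian open subset. Let a group $Q$ act on $Y$ by homeomorphisms, and let $t$ be central in $Q$. We set
$$E_t=U\setminus\bigcup_{j\geq1}t^jU.$$

\begin{defi}
An irreducible closed subset $Z\subset Y$ \textsf{escapes} under $t$ if $\bigcup_{j\in\Z}t^jZ$ is dense and $\bigcup_{j\geq0}t^{-j}Z$ is not. A \textsf{wall} of $t$ is a maximal subset that escapes under $t$.
\end{defi}

The definition does not involve $U$, so $Q$ permutes the walls of $t$. Walls are proper subsets of $Y$. Since the dimension is finite, every escaping subset lies in a wall.

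\begin{lem}\label{walls}
\begin{itemize}
\item[(i)] There is a proper closed $t$-invariant subset $C_t\subset Y$ such that every point of $\bigcup_{j\in\Z}t^jE_t$ lies in $C_t$ or in a wall of $t$.
\item[(ii)] The walls of $t$ form finitely many $\langle t\rangle$-orbits. If $Q_W$ is the stabilizer of a wall $W$, then $Q_W\langle t\rangle$ has finite index in $Q$ and $Q_W$ contains no $t^j$ with $j\neq0$.
\end{itemize}
\end{lem}

\begin{proof}
Let $W_1,\dots,W_s$ be the closures in $Y$ of the irreducible components of $E_t$, which is closed in $U$. For $j\geq1$, the open subsets $W_i\cap U$ and $W_i\cap t^jU$ of $W_i$ are disjoint, so the second is empty. Hence $\bigcup_{j\geq0}t^{-j}W_i$ misses the nonempty open set $U\setminus W_i$. Thus $W_i$ escapes as soon as its $t$-orbit is dense. We get (i) by taking for $C_t$ the closure of the union of the orbits of the other $W_i$.

Let $W$ be a wall, and let $C$ be the closure of $\bigcup_{j\geq0}t^{-j}W$. The closed sets $t^{-j}C$ decrease. Their intersection $C_\infty$ is a proper closed $t$-invariant subset, so it contains no $t^jW$. Since $U$ is noetherian, $t^{-j}W\cap U\subset C_\infty$ for large $j$. By irreducibility, $t^{-j}W\cap U$ is then empty.

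There is therefore a least $j\in\Z$ such that $t^jW$ meets $U$. For this $j$ we have $t^jW\cap U\subset E_t$, so $t^jW\subset W_i$ for some $i$. This $W_i$ has a dense orbit, hence escapes, and $t^jW=W_i$ by maximality.

So there are finitely many $\langle t\rangle$-orbits of walls. The stabilizer in $Q$ of the orbit of $W$ is $Q_W\langle t\rangle$, which thus has finite index. Finally, an escaping subset cannot be $t$-periodic.
\end{proof}

We apply this to orbit spaces. Let $\Omega_0\subset\Omega$ be either $\cX(\overline\F_p)\subset\hat\cX(\overline\F_p)$ or $X(\kk)\subset\hat X(\kk)$. For a normal subgroup $\Gamma$ of $G$, give $Y=\Omega/\Gamma$ the quotient topology. The projection $\pi\colon\Omega\to Y$ is open, $Y$ is irreducible, and $G/\Gamma$ acts on it.

\begin{lem}
The space $Y$ has Krull dimension at most $n$.
\end{lem}

\begin{proof}
Translate a finite chain of irreducible closed subsets so that the smallest one meets $\pi(\Omega_0)$. Let $Z\subsetneq Z_1$ be two of its members. The map $\Omega_0\cap\pi^{-1}Z_1\to Z_1$ is open. So the image of each irreducible component of its source contains a nonempty open subset of $Z_1$, and is not contained in $Z$. Hence $\dim(\Omega_0\cap\pi^{-1}Z)<\dim(\Omega_0\cap\pi^{-1}Z_1)$.
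\end{proof}

\begin{pro}\label{abel}
Let $G$ be any finitely generated subgroup of $\Bir(X)$. There are $q$ and $x\in\cX(\F_q)$ such that the image of $G_x^+$ in $G/G'$ has finite index.
\end{pro}

\begin{proof}
We work over $\overline\F_p$, with $Y=\Omega/G'$, $Q=G/G'$ and $U=\pi(\Omega_0)$. The Frobenius map acts on $Y$ and commutes with $Q$. Let $t_1,\dots,t_r$ generate $Q$, and let $\mathcal W$ be the set of all walls of $t_1,\dots,t_r$.

By Lemma \ref{walls}, the quotients $Q/Q_W$ for $W\in\mathcal W$ are finite in number and have rank one. Choose $g\in G$ whose image has infinite order in each of them. Then $\mathcal W$ is the union of the $\langle g\rangle$-orbits of finitely many walls $W_1,\dots,W_s$.

Each wall has a translate $W$ that meets $U$, and $W$ is determined by the closed subset $\Omega_0\cap\pi^{-1}W$. That subset is defined over a finite field. Hence some power $F^e$ preserves every $W_i$.

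The closed set $C=\bigcup_iC_{t_i}\cup\bigcup_iW_i$ is a proper subset of $Y$. By Theorem \ref{hru}, there are a multiple $m$ of $e$ and a point $x\in\Omega_0\setminus\pi^{-1}C$ with $gx=F^mx$. Put $y=\pi(x)$. Then $g^ay=F^{ma}y$ for all $a\in\Z$, so no $g^ay$ lies in any $W_i$. Thus $y$ lies in no wall of $\mathcal W$, and Lemma \ref{walls}(i) gives
$$y\notin t_i^jE_{t_i}\qquad\text{for all $i$ and $j$.}$$

Choose $q$ with $x\in\cX(\F_q)$. The orbit $Gx$ consists of $\F_q$-points, so $Qy\cap U$ lies in the finite set $\pi(\cX(\F_q))$. If $y$ were not $t_i$-periodic, there would be a largest $j\geq0$ with $t_i^{-j}y\in U$, and then $y\in t_i^jE_{t_i}$. Hence $y$ is periodic under every $t_i$.

Since $Q$ is abelian, the stabilizer of $y$ has finite index in $Q$. This stabilizer is the image of $G_x$, and \eqref{index} concludes the proof.
\end{proof}

Together with (N2) and Corollary \ref{local}, this gives another proof of Golota's bound.

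\begin{cor}[\cite{Go}]\label{golota}
If $N\subset\Bir(X)$ is finitely generated and nilpotent, then $d(N)\leq n$.
\end{cor}

\section{Dynamics and finitely generated groups of maximal length}

In this section $N\subset\Bir(X)$ is finitely generated and nilpotent, with $d(N)=n$. Our aim is to prove that $\dl(N)=n$, with no passage to a subgroup of finite index. This concerns only the abstract group $N$, so we may change the ground field: we descend $X$ and $N$ to a finitely generated field, and embed that field in $\C$ or in $\overline\Q_p$.

We say that $N$ \textsf{preserves a fibration} if it preserves a subfield of $\kk(X)$, containing $\kk$, of transcendence degree strictly between $0$ and $n$. By (N3), this holds as soon as
\begin{itemize}
\item[$(*)$] some $z\in N$ of infinite order centralizes a subgroup of finite index and has a nonconstant invariant rational function.
\end{itemize}
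Indeed, one takes the field of invariants of a central power of $z$.

\begin{lem}\label{surface}
If $n=2$ and $\kk=\C$, then $N$ preserves a fibration.
\end{lem}

\begin{proof}
Let $H$ be a torsion-free subgroup of finite index, of class $c\geq2$. Choose $h\in H$ and $u\in\gamma_{c-1}(H)$ with $z=[h,u]\neq1$. Since $z^{j^2}=[h^j,u^j]$, the degree of $z^{j^2}$ grows at most exponentially in $j$. So $z$ has dynamical degree $1$. Replace $z$ by a power that is central in $N$.

If $z$ preserves a unique fibration, then $N$ preserves it. Otherwise, by Theorem \ref{df}, we may assume that $z\in\Aut^0(S)$. Let $A$ be the identity component of the Zariski closure of $\langle z\rangle$. It is commutative and of positive dimension. The group $N$ commutes with a dense subgroup of $A$, hence with $A$.

If $A$ had an open orbit, every birational map commuting with $A$ would belong to $A$, and $N$ would be abelian. So, by Rosenlicht's theorem, the $N$-invariant field $\C(S)^A$ has transcendence degree $1$.
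\end{proof}

\begin{lem}\label{regular}
If $n\geq3$, one of the following holds:
\begin{itemize}
\item $N$ acts by automorphisms on a smooth variety birational to $X$;
\item $N$ satisfies $(*)$.
\end{itemize}
\end{lem}

\begin{proof}
Take $X$ smooth and $\Omega=\hat X(\kk)$. Choose a central series $1=N_0\subset\dots\subset N_s=N$ with cyclic factors. Suppose that $N_i$ preserves a nonempty noetherian open subset $V\subset\Omega$, as $N_0$ does. Write $N_{i+1}=\langle N_i,t\rangle$. We apply Lemma \ref{walls} to $Y=\Omega/N_i$, $Q=N/N_i$ and $U=\pi(V)$.

\smallskip
\emph{1. Neither $t$ nor $t^{-1}$ has a wall.} Put $U_1=U\setminus(C_t\cup C_{t^{-1}})$. This set misses $E_t$ and $E_{t^{-1}}$, and the subset we removed is $t$-invariant. By quasi-compactness, there is $m$ such that
$$U_1\subset\bigcup_{j=1}^mt^jU_1\qquad\text{and}\qquad U_1\subset\bigcup_{j=1}^mt^{-j}U_1.$$
So $\bigcup_{j=0}^{m-1}t^jU_1$ is $t$-invariant. Its preimage in $\Omega$ is noetherian and $N_{i+1}$-invariant. If this happens for every $i$, the first alternative holds by \S\ref{glob}.

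\smallskip
\emph{2. One of them, say $t$, has a wall $W$.} We may assume that $W$ meets $U$. Then $V\cap\pi^{-1}W$ is dense in $\pi^{-1}W$, so $\pi^{-1}W$ has finitely many irreducible components. One of them, say $Z$, has a dense $t$-orbit. Put $m=\dim Z\leq n-1$.

The stabilizer $N_W$ of $W$ is normal in $N^*=N_W\langle t\rangle$, and $N^*$ has finite index in $N$. Let $K$ be a torsion-free characteristic subgroup of finite index in $N_W$ that preserves $Z$. It is normal in $N^*$, so it preserves every $t^jZ$. By (N1), $\dl(K)\geq n-1$.

By Corollary \ref{golota}, the image of $K^{(m)}$ in $\Bir(Z)$ is finite, say of order $e$. Let $a\in K^{(m)}$. Since $t$ normalizes $K^{(m)}$, the element $a^e$ acts trivially on every $t^jZ$. These subsets have dense union, so $a^e=1$, and therefore $a=1$. Thus $\dl(K)\leq m$, which forces $m=n-1$.

The nontrivial normal subgroup $K$ contains an element $z\neq1$ of the center of $N^*$. It has infinite order and preserves the infinitely many hypersurfaces $t^jZ$ that meet $X$. Theorem \ref{hyp} gives $(*)$.
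\end{proof}

\begin{lem}\label{auto}
Suppose that $n\geq3$, that $X$ is smooth and that $N\subset\Aut(X)$. Then $(*)$ holds after a change of the ground field to some $\overline\Q_p$.
\end{lem}

\begin{proof}
Choose $\cX$ so that $N$ acts by automorphisms and there is a point $x\in\cX(\F_p)$. Then $H=N_x^+$ has finite index in $N$. It acts on the polydisk $\Z_p^n$ of \S\ref{disk}, which is an open subset of $\cX(\Q_p)$. We have $\dl(H)=n$, so $H$ has class $c\geq3$.

Choose $h\in H$ and $u\in\gamma_{c-1}(H)$ with $z=[h,u]\neq1$. The element $z$ is central in $H$. Both $u$ and $z$ lie in the center of $H'$, because $c-1\geq2$ and $[\gamma_{c-1}(H),\gamma_2(H)]=1$. Put $\eta=\log u$ and $\zeta=\log z$.

By Lemmas \ref{lie} and \ref{flag}, the algebra $\h(H')$ has derived length $n-1$ and rank at most $n-1$. By Lemma \ref{flag} again, its center has rank $1$. Hence $\eta=f\zeta$ for some $f$ in the fraction field of $\cT$. From $h\eta h^{-1}=\eta+\zeta$ and $h\zeta h^{-1}=\zeta$ we get $h(f)=f+1$. So $f$ is not constant.

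Let $\Delta\subset\Z_p^n$ be the nonempty open set where a denominator of $f$, the differential $df$ and the field $\zeta$ are all nonzero. Then $f(\Delta)$ is open in $\Q_p$, so it contains infinitely many rational numbers $\rho=a/b$. For each of them, $L_\rho=\Delta\cap f^{-1}(\rho)$ is a $p$-adic submanifold of dimension $n-1$. The element $v_\rho=u^bz^{-a}$ has logarithm $(bf-a)\zeta$. It is therefore nontrivial and fixes $L_\rho$ pointwise.

An algebraic subset of dimension at most $n-2$ cannot contain $L_\rho$. So the fixed locus of $v_\rho$ in $\cX_{\overline\Q_p}$ has an irreducible component $D_\rho$ of dimension $n-1$ that meets $L_\rho$. Since $z$ commutes with $v_\rho$, the hypersurface $D_\rho$ is $z$-periodic.

Suppose that $D_\rho=D_{\rho'}$ with $\rho'=a'/b'\neq\rho$. Then $v_\rho^{b'}v_{\rho'}^{-b}=z^{a'b-ab'}$ fixes a point of $\Delta$. So $\zeta$ vanishes at this point, which is absurd.

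Hence $z$ has infinitely many periodic hypersurfaces. Theorem \ref{hyp}, applied to their orbits, gives $(*)$.
\end{proof}

\begin{pro}\label{exact}
Let $N\subset\Bir(X)$ be finitely generated and nilpotent. If $d(N)=n$, then $\dl(N)=n$.
\end{pro}

\begin{proof}
We argue by induction on $n$, for all ground fields at once.

If $n=1$, then $N$ has a central element of infinite order. So $X$ has genus $0$ or $1$, and the centralizer of such an element in $\Bir(X)$ is abelian.

Let $n\geq2$. By Lemmas \ref{surface}, \ref{regular} and \ref{auto}, we may assume that $N$ preserves a subfield $L$ of transcendence degree $m$, with $0<m<n$. Replace $L$ by its algebraic closure in $\kk(X)$, and let $K$ be the kernel of the action of $N$ on $L$. Then $N/K$ acts faithfully on a variety of dimension $m$. The group $K$ acts faithfully on the geometric generic fibre, an irreducible variety of dimension $n-m$. By (N1) and Corollary \ref{golota},
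$$n=d(N)\leq d(K)+d(N/K)\leq(n-m)+m.$$
So $d(K)=n-m$ and $d(N/K)=m$. By induction, $\dl(K)=n-m$ and $\dl(N/K)=m$. Hence $\dl(N)\leq n$.
\end{proof}

\section{Conclusion}

It remains to control the torsion of a group that is not finitely generated.

\begin{lem}\label{torsion}
Suppose that $X$ is rationally connected or not uniruled. Every periodic locally nilpotent subgroup $T\subset\Bir(X)$ has a finite characteristic subgroup $\Phi$ whose centralizer in $T$ is abelian.
\end{lem}

\begin{proof}
The group $T$ is locally finite, and is the direct sum of its primary components $T_\ell$. Take $J$ and $r$ as in Theorem \ref{jordan}. For $\ell>J$, the group $T_\ell$ is abelian. It therefore suffices to treat each $T_\ell$ with $\ell\leq J$.

Such a group has an abelian subgroup of finite index, in which at most $\ell^r$ elements are killed by $\ell$. So $T_\ell$ has a subgroup $D\simeq(\Q_\ell/\Z_\ell)^s$ of finite index. It is the smallest subgroup of finite index, hence characteristic.

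Let $C$ be the centralizer in $T_\ell$ of the $\ell^2$-torsion subgroup $D[\ell^2]$. The kernel of $\mathsf{GL}_s(\Z_\ell)\to\mathsf{GL}_s(\Z/\ell^2)$ is torsion-free, so $C$ centralizes $D$. Write $C=\Phi_0D$ with $\Phi_0$ a finite subgroup, and let $\ell^a$, with $a\geq2$, be a multiple of the exponent of $\Phi_0$.

The elements of $C$ whose order divides $\ell^a$ form the finite group $\Phi_\ell=\Phi_0D[\ell^a]$, which is characteristic in $T_\ell$. An element of $T_\ell$ that centralizes $\Phi_\ell$ lies in $C$, and commutes with $\Phi_0$ and $D$. It thus lies in the center of $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The number $d(N)$ is the supremum of $d(N_1)$ over the finitely generated subgroups $N_1$ of $N$. So $d(N)\leq n$ by Corollary \ref{golota}. If $d(N)=n$, then every finite subset of $N$ lies in a finitely generated subgroup $N_1$ with $d(N_1)=n$. By Proposition \ref{exact}, $\dl(N_1)=n$, and hence $\dl(N)=n$. This is the second assertion.

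For the first, we prove the following claim. \emph{Let $K$ be a locally nilpotent normal subgroup of a group $G$. Suppose that $K$ embeds in $\Bir(V)$, where $V$ has dimension $m$ and is rationally connected or not uniruled. Then $G$ has a subgroup $G_0$ of finite index with $\dl(K\cap G_0)\leq m$.}

If $m=0$ or $d(K)=m$, take $G_0=G$. Otherwise $K^{(m-1)}\subset T(K)$. Lemma \ref{torsion} gives a finite characteristic subgroup $\Phi$ of $T(K)$, which is normal in $G$. Its centralizer $G_0$ has finite index in $G$, and $(K\cap G_0)^{(m-1)}$ lies in the abelian group $T(K)\cap G_0$. This proves the claim.

Now let $X\dashrightarrow S$ be the maximal rationally connected fibration. It is $\Bir(X)$-equivariant, and $S$ is not uniruled \cite{GHS}. Let $K$ be the kernel of the action of $N$ on $S$. It acts faithfully on the geometric generic fibre, which is rationally connected of dimension $n-\dim S$.

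Apply the claim to $K\subset N$, and to $N/K$ as a subgroup of itself. We obtain a subgroup $N_0$ of finite index in $N$ such that $\dl(K\cap N_0)\leq n-\dim S$ and $\dl(N_0K/K)\leq\dim S$. Thus $\dl(N_0)\leq n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{burnside}]
Let $G$ be periodic and generated by a finite symmetric set $\Sigma$, and take $\cX$ as in \S\ref{glob}. By Corollary \ref{local}, every $G_x^+$ is trivial. So $|G_x|\leq q^{n^2+n}$ for all $x\in\cX(\F_q)$, by \eqref{index}.

By the Lang--Weil estimates, there is $C>0$ such that, for all large powers $q$ of $p$ and all $s\in\Sigma$,
$$q^n/2\leq|\cX(\F_q)|\leq2q^n,\qquad |\cX(\F_q)\setminus U_s|\leq Cq^{n-1}.$$
Put $R=\lfloor q/(4C)\rfloor$, and let $B(R)$ be the ball of radius $R$ in $G$.

Let $g=s_j\cdots s_1$ with $j\leq R$. If $x\in\cX(\F_q)$ and $gx\notin\cX(\F_q)$, then $s_{i-1}\cdots s_1x\in\cX(\F_q)\setminus U_{s_i}$ for some $i$. Since $G$ acts by bijections on $\Omega$, there are at most $RCq^{n-1}\leq q^n/4$ such points $x$. So each $g\in B(R)$ sends at least half of $\cX(\F_q)$ into $\cX(\F_q)$.

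By double counting, some $x\in\cX(\F_q)$ is sent into $\cX(\F_q)$ by at least half of the elements of $B(R)$. Hence
$$|B(R)|\leq2\,|\cX(\F_q)|\,|G_x|\leq4q^{n^2+2n}.$$
As $q$ runs through all large powers of $p$, this shows that $G$ has polynomial growth. By Gromov's theorem \cite{Gr}, $G$ is virtually nilpotent. Being finitely generated and periodic, it is finite.

Periodic subgroups of $\Bir(X)$ are thus locally finite. The other assertions follow from Theorem \ref{jordan} and the remarks after it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{solvable}]
Let $P$ be a torsion-free nilpotent quotient of $G$. Its derived length is attained on a finitely generated subgroup, so we may assume that $G$ is finitely generated. Take $x$ as in Proposition \ref{abel}. By (N2), the image of $G_x^+$ in $P$ has finite index. By (N1) and Corollary \ref{local},
$$\dl(P)\leq\dl(G_x^+)\leq2n.\qedhere$$
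\end{proof}

\begin{egs}
\emph{1.} There are finitely generated nilpotent groups of triangular automorphisms of $\mathbb A^n$ with $\vdl=n$; see \cite{Ab} and \cite[\S6]{Go}. So the bound in Theorem \ref{main} is optimal. The subgroup of finite index is needed in general: a Sylow $2$-subgroup of the symmetric group $\mathfrak S_8$ has derived length $3$ and acts faithfully on $\P^1\times\P^1$.

\smallskip
\emph{2.} The bound in Theorem \ref{solvable} is optimal. Fix a transcendental number $\tau\in\C$. Let $G\subset\Bir(\P^n(\C))$ be generated by the maps
$$x_i\mapsto x_i+\tau P,\qquad x_i\mapsto(1+\tau P)x_i,\qquad P\in\Q[x_1,\dots,x_{i-1}],$$
each of which fixes the other coordinates. This group is triangular, hence solvable.

It acts on the localization $\Lambda$ of $\Q[\tau,x_1,\dots,x_n]$ at the prime $(\tau)$, trivially modulo $\tau$. So its image $G_j$ in $\Aut(\Lambda/\tau^j\Lambda)$ is torsion-free and nilpotent. The commutator of $\mathrm{id}+\tau^a\xi+\cdots$ and $\mathrm{id}+\tau^b\xi'+\cdots$ is $\mathrm{id}+\tau^{a+b}[\xi,\xi']+\cdots$.

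The leading terms of the generators are the fields $P\partial_i$ and $Px_i\partial_i$. Let $\mathfrak b_m$ be the Lie algebra spanned by those with $i\geq m$. We have $[\partial_m,x_m\partial_m]=\partial_m$ and $[\partial_m,\mathfrak b_{m+1}]=\mathfrak b_{m+1}$. Hence $\mathfrak b_m^{(2)}\supset\mathfrak b_{m+1}$, and $\partial_n\in\mathfrak b_1^{(2n-1)}$.

By multilinearity, some balanced iterated bracket of $2^{2n-1}$ leading terms is nonzero. The corresponding commutator of generators is a nontrivial element of $G_j^{(2n-1)}$ when $j>2^{2n-1}$. For such $j$ we get $\dl(G_j)=2n$.
\end{egs}

\end{document}
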